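\documentclass[twoside,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{subsec}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ft}{\mathfrak t}
\newcommand{\wt}{\widetilde}

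\begin{document}

\title[Strong approximation]{Strong approximation for homogeneous spaces with alternating stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=\SL_N/H$ over a number field, where $H$ is an alternating group, a symmetric group, or a spin double cover of one of them, of degree at least $6$. Fix a generating set of ramification types containing the $3$-cycles. We prove that the Brauer--Manin obstruction is the only obstruction to approximating local points at finitely many places by a rational point having only these types of ramification at all other places.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a number field, let $H\subset \SL_N(k)$ be a finite group, and set $X=\SL_N/H$. For a field $K\supset k$, the orbits of $\SL_N(K)$ in $X(K)$ correspond to conjugacy classes of homomorphisms $\Gamma_K\to H$. Weak approximation for $X$ in a finite set of places $S$ is therefore the Grunwald problem: do given homomorphisms $\Gamma_{k_v}\to H$, $v\in S$, come from a global one?

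For connected or abelian stabilizers, Borovoi \cite{Bo} showed that weak approximation is controlled by a Brauer--Manin obstruction. Borovoi and Schlank \cite{BS} computed that obstruction, for any stabilizer, from its largest quotient of multiplicative type. For finite nonabelian $H$ a larger part of the Brauer group is needed. Its sufficiency was proved for supersolvable $H$ by Harpaz and Wittenberg \cite{HW2} and for solvable $H$ by Demeio \cite{De}. For nonsolvable stabilizers see \cite{BN} and \cite{Sc}. Weak approximation for $H=A_n$ follows from the recent solution of Noether's problem for these groups \cite{No}.

Weak approximation gives no control of the places outside $S$. Loughran and Santens \cite{LS} introduced a form of strong approximation that does. Let $\cC$ be a Galois-stable union of conjugacy classes in $H(-1)=\Hom(\widehat\ZZ(1),H)$. At a finite place $v\nmid |H|$, restriction to tame inertia attaches to a point of $X(k_v)$ a class in $H(-1)$, its \emph{ramification type}. Let $X(k_v)_\cC$ be the set of points whose type is trivial or lies in $\cC$. Let $X(\mathbf A)_\cC$ be the restricted product of all the $X(k_v)$ with respect to these open subsets. Set
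$$\Br_\cC X=\{\alpha\in\Br X:\ \alpha \text{ vanishes on } X(k_v)_\cC \text{ for almost all } v\}.$$
The set $X(\mathbf A)_\cC^{\Br}$ of points orthogonal to $\Br_\cC X$ is closed and contains $X(k)$. When $\cC$ generates $H$, the conjectures of \cite{LS} predict that $X(k)$ is dense in it. This \emph{strong Grunwald problem} is the existence statement underlying their version of the Malle--Bhargava heuristics.

Let $\wt A_n$ be the nonsplit central extension of $A_n$ by $\ZZ/2$. Let $\wt S_n$ be either of the two central extensions of $S_n$ by $\ZZ/2$ that contain $\wt A_n$. By a $3$-cycle in $\wt S_n$ we mean an element of order $3$ lying over a $3$-cycle.

\begin{thm}[proved in \S\ref{s:general}]\label{t:main}
Let $H$ be $A_n$, $\wt A_n$ or $S_n$ with $n\ge4$, or $\wt S_n$ with $n\ge 6$. Assume that $\cC$ generates $H$ and contains all $3$-cycles. Then $X(k)$ is dense in $X(\mathbf A)_\cC^{\Br}$.
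\end{thm}

The main work concerns the case where only $3$-cycles are allowed, and there the answer is explicit. For $d\in K^*$, let $\cP_d(K)$ be the set of homomorphisms $\Gamma_K\to S_n$ with sign character $\chi_d$, up to conjugation by $A_n$. Define $\wt\cP_d(K)$ in the same way from $\wt S_n$ and $\wt A_n$. For $d=1$ these sets are $H^1(K,A_n)$ and $H^1(K,\wt A_n)$. Let $w(\rho)\in(\Br K)[2]$ be the obstruction to lifting $\rho$ to $\wt S_n$. We call a homomorphism \emph{mild} at a finite place if the image of inertia is trivial or generated by a $3$-cycle.

In the next two theorems $d\in k^*$, and $S$ is a finite set of places containing the archimedean places and those ramified in $k(\sqrt d)$.

\begin{thm}[proved in \S\ref{s:fixed}]\label{t:fixed}
Let $n\ge4$ and let $\rho_v\in\cP_d(k_v)$ for $v\in S$. There exists $\rho\in\cP_d(k)$ with localizations $\rho_v$, mild at every place outside $S$, if and only if
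\begin{equation}\label{e:rec}
\sum_{v\in S}\inv_v w(\rho_v)=0 .
\end{equation}
In that case $\rho$ can be chosen with image containing $A_n$.
\end{thm}

\begin{thm}[proved in \S\ref{s:cover}]\label{t:cover}
Assume that $n\ge 6$, or that $n\ge4$ and $d=1$. Every family $\wt\rho_v\in\wt\cP_d(k_v)$, $v\in S$, comes from an element of $\wt\cP_d(k)$ which is mild at every place outside $S$ and whose image contains $\wt A_n$.
\end{thm}

For example, let $2r\le n$. An $A_n$-field of degree $n$ over $\QQ$ with $r$ complex places, mild at all primes, exists exactly when $4\mid r$. Thus the obstruction \eqref{e:rec}, which is transcendental, does occur, although $\SL_N/A_n$ is stably rational.

Mestre \cite{Me} constructed $A_n$-covers of the line ramified only in $3$-cycles, and Serre \cite{Se2} studied their lifts to $\wt A_n$. Specializing Mestre's covers gives everywhere mild $A_n$-extensions of $\QQ$, see \cite[\S2]{KNS}. The new point here is that the completions are arbitrary, including at the wild places. We know of no earlier case of the strong Grunwald problem for an infinite family of nonabelian simple groups in which $\cC$ omits some nontrivial class.

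The proof uses the matrix equation $YL-LY=ee^*-1$ of the Calogero--Moser system \cite{KKS} and the known symmetry between its two matrices \cite{Wi}. We take $Y$ symmetric and $L$ skew. Then $L$ is the Lax matrix with zero momenta, which is also the starting point of \cite{No}. For fixed $L$ and $e$ the matrices $Y$ form an affine space. We show that the algebras $k[Y]$ ramify only in $3$-cycles outside codimension two, and we use class field theory to find an $L$ for which this affine space has a suitable point over every completion.

\begin{rem}
We do not treat sets $\cC$ without the $3$-cycles. Nor do we settle the question for arbitrary finite $H$, which contains the inverse Galois problem.
\end{rem}

\noindent\emph{Notation.}
All fields have characteristic $0$. We write $\Gamma_K$ for the absolute Galois group, $\chi_a$ for the quadratic character of $a\in K^*$, and $(a,b)$ for the quaternion symbol. Homomorphisms are continuous, and embeddings $\bar k\to\bar k_v$ are fixed. We set $R[\sqrt b]=R[t]/(t^2-b)$. Throughout, $m=\lfloor n/2\rfloor$, and $z$ is the nontrivial element of $\ker[\wt S_n\to S_n]$.

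\section{Preliminaries on the spin class and on approximation}

An \emph{orientation} of a quadratic space $V$ of dimension $n$ over $K$ is an element $\omega\in\Lambda^nV$ with $(\omega,\omega)=d$. An \'etale algebra is a quadratic space under its trace form. By Galois descent, after fixing $\sqrt d$, the set $\cP_d(K)$ classifies oriented \'etale algebras of rank $n$. Over a local field, the class of a fibre in a family of oriented algebras is locally constant. The same holds for classes in $\wt\cP_d$.

We recall that lifts to $\wt S_n$ of two disjoint transpositions have commutator $z$, and that the preimage of the Klein four-group of $A_4$ is the quaternion group.

\begin{lem}\label{l:w}
\begin{enumerate}
\item[(a)] The class $w(E)$ depends only on the trace form of $E$.
\item[(b)] At a discrete valuation where the inertia group has odd order, $w(E)$ is unramified. In particular it vanishes if the field is local.
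\item[(c)] Let $K$ be local of odd residue characteristic, $\pi$ a uniformizer, $s$ a unit, $b_1,b_2$ elements of odd valuation, and $U$ an unramified algebra. Then
\begin{align*}
w\big((K(\sqrt\pi)\otimes K[\sqrt s])\times U\big)&=(\pi,-s),\\
w\big(K(\sqrt{b_1})\times K(\sqrt{b_2})\times U\big)&=(b_1,b_2).
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
The class $w$ is $w_2$ or $w_2+w_1^2$, where $w_i$ are the Stiefel--Whitney classes of the permutation representation. By Serre's formula \cite{Se1}, the Hasse--Witt invariant of the trace form is $w_2(E)+(2,\operatorname{disc}E)$. This gives (a), and the Whitney sum formula gives (c). For (b), let $D\supset I$ be the decomposition and inertia groups in $S_n$. Since $|I|$ is odd, $H^2(D,\ZZ/2)=H^2(D/I,\ZZ/2)$.
\end{proof}

\begin{subsec}\label{ss:tools}
We use three standard results.

(D) \emph{Dirichlet's theorem.} Let $S$ be a finite set of places of a number field $F$, containing the archimedean ones, and let $a_v\in F_v^*$ for $v\in S$. There exists $a\in F^*$ that is arbitrarily close to $a_v$ at the finite places of $S$, has the same signs at the real places, and is a unit outside $S$ except at one place, where it has valuation $1$. This place may be taken of absolute degree one and outside any given finite set.

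(SA) The complement of a closed subset of codimension at least $2$ in $\Aff^r_k$ satisfies strong approximation off any one place \cite[Lemma 1.8]{HW1}.

(PT) Let $M$ be a finite Galois module killed by $2$, with dual $M^\vee$. Let $T$ be a finite set containing the archimedean places, the places over $2$, and the places where $M$ ramifies. Let $\xi_v\in H^1(k_v,M)$ be given for all $v$, almost all zero. Suppose that $\sum_v\langle\xi_v,\eta\rangle=0$ for all $\eta\in H^1(k,M^\vee)$ unramified outside $T$. Then some $\xi\in H^1(k,M)$ equals $\xi_v$ for $v\in T$ and differs from $\xi_v$ by an unramified class for $v\notin T$. This follows from the Poitou--Tate sequence \cite[(8.6.10)]{NSW}, since outside $T$ the unramified subgroups are exact annihilators of each other.
\end{subsec}

\section{Calogero--Moser triples}

\begin{defn}
A \emph{triple} $\ft=(V,L,e)$ over $K$ consists of a nondegenerate quadratic space $V$ of dimension $n$, a skew-adjoint operator $L$ with $n$ distinct eigenvalues, and a vector $e$ with $(e,L^je)=\Tr L^j$ for all $j\ge0$. An orientation of $\ft$ is an orientation of $V$. Write $ee^*$ for the operator $x\mapsto(e,x)e$, and set
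$$\cY(\ft)=\{Y \text{ self-adjoint}:\ YL-LY=ee^*-1\}.$$
Let $\cY^\circ(\ft)$ be the open subset where $Y$ has distinct eigenvalues. The \'etale algebras $K[Y]$, for $Y\in\cY^\circ(\ft)(K)$, are the \emph{members} of $\ft$.
\end{defn}

\begin{lem}\label{l:basic}
The variety $\cY(\ft)$ is an affine space under $K[L^2]$, of dimension $n-m$. For $Y\in\cY(\ft)$ we have
\begin{equation}\label{e:trace}
(e,Be)=\Tr B\quad\text{for every operator $B$ commuting with $Y$.}
\end{equation}
For every member $E=K[Y]$, the map $x\mapsto xe$ is an isometry $E\to V$.
\end{lem}

\begin{proof}
The image of $Y\mapsto YL-LY$ is the orthogonal complement of the centralizer $K[L]$ under the trace pairing. By definition of a triple, it contains $ee^*-1$. The adjoint of a solution is a solution, so averaging gives a self-adjoint one. The self-adjoint part of $K[L]$ is $K[L^2]$. Multiplying the equation by $B$ and taking traces gives \eqref{e:trace}, which implies the last assertion.
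\end{proof}

In particular, the members of an oriented triple are oriented, and they all have the same trace form.

\begin{subsec}\label{ss:Rb}\emph{Description in terms of $L$.}
The algebra $K[L]$ has an involution $\iota$ with $\iota L=-L$. The map $x\mapsto xe$ identifies $V$ with $K[L]$, equipped with the form $\Tr(x\,\iota x')$. So every triple is of the following form, denoted $\ft(R,b)$. Here $R$ is an \'etale algebra of rank $m$, the element $b\in R^*$ generates $R$, and
$$V=R[\lambda]/(\lambda^2+b),\qquad L=\lambda,\qquad e=1.$$
If $n$ is odd, $V$ has one more factor $K$, on which $L=0$. We set $R_b=R[\sqrt b]$, again with one more factor $K$ if $n$ is odd. The trace form of $R_b$ is isometric to $V$.

Over $\bar K$, in the basis of idempotents of $V$, all entries of $ee^*$ equal $1$. If $\lambda_i$ are the eigenvalues of $L$, the elements of $\cY(\ft)$ are therefore given by
\begin{equation}\label{e:matrix}
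Y_{ij}=\frac1{\lambda_j-\lambda_i}\quad(i\ne j),\qquad Y_{ii}=p_i,
\end{equation}
where $p_i=p_j$ whenever $\lambda_i=-\lambda_j$. The $K$-points correspond to $p\in R$ (to $p\in R\times K$ if $n$ is odd).

Let $r_1,\dots,r_m$ be a basis of $R$ with discriminant $\delta$. Take the wedge product of the $r_i$, the $r_i\lambda$ and, for odd $n$, the last idempotent, and divide it by $2^m\delta$. The result is independent of the basis and has square length $N(b)$. Hence orientations correspond to elements $c\in K^*$ with $N(b)=dc^2$. Replacing $L$ by $uL$, with $u\in R^*$, in the same oriented space replaces $(b,c)$ by $(u^2b,N(u)c)$. We set
$$\cQ_d(R)=\{(b,c)\in R^*\times K^*:\ N(b)=dc^2\}\,/\,\{(u^2,N(u)):u\in R^*\}.$$
Let $M$ be the kernel of the norm $\mathrm{Res}_{R/K}\,\mu_2\to\mu_2$. Hilbert's Theorem 90 gives $\cQ_1(R)=H^1(K,M)$. If $\cQ_d(R)$ is nonempty, it is a torsor under this group.
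\end{subsec}

Let $Z(\ft)\subset\cY(\ft)$ be the closed subset where the characteristic polynomial of $Y$ is divisible, over $\bar K$, by the square of a quadratic polynomial. Outside $Z(\ft)$ there is at most one multiple eigenvalue, of multiplicity at most $3$.

\begin{prop}\label{p:codim}
There is a dense open subset of the space $\Aff^m$ of characteristic polynomials of $L$ over which $\cY^\circ(\ft)\neq\emptyset$ and $Z(\ft)$ has codimension at least $2$ in $\cY(\ft)$.
\end{prop}

We fix such an open subset, defined over $\QQ$, and call the corresponding triples \emph{general}.

\begin{proof}
We work over an algebraically closed field and fix $V$. Consider the variety of all solutions $(Y,L,e)$ of $YL-LY=ee^*-1$, with $Y$ self-adjoint and $L$ skew-adjoint. We claim that the locus where the eigenvalues of $Y$ have multiplicities $n_1,\dots,n_r$ has dimension at most
\begin{equation}\label{e:dim}
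\dim O(V)+n-\sum_j\lfloor n_j/2\rfloor .
\end{equation}

A self-adjoint operator is an orthogonal sum of Jordan blocks. A block of size $s$ with eigenvalue $y$ has a basis $u_1,\dots,u_s$ with $(Y-y)u_i=u_{i+1}$ (where $u_{s+1}=0$) and $(u_i,u_j)=\delta_{i+j,s+1}$. Let $e'=\sum a_iu_i$ be the component of $e$ in this block. The projection onto the block commutes with $Y$, so \eqref{e:trace} gives
$$(e',e')=s,\qquad (e',(Y-y)^le')=0\quad(l\ge1).$$
Let $i$ be the least index with $a_i\neq0$. The first equation gives $2i\le s+1$. For $l=s+1-2i$ we have $(e',(Y-y)^le')=a_i^2$, so $l=0$. Thus $s$ is odd, $a_i^2=s$, and $e'$ depends on at most $(s-1)/2$ parameters. Hence, for given $Y$, the vector $e$ depends on at most $\sum_j\lfloor (n_j-1)/2\rfloor$ parameters.

Let $\mathfrak c$ be the space of skew-adjoint operators commuting with $Y$. The operators of the same Jordan type as $Y$ depend on $r+\dim O(V)-\dim\mathfrak c$ parameters. For given $(Y,e)$, the operator $L$ is determined modulo $\mathfrak c$. Adding these dimensions gives \eqref{e:dim}.

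Now restrict to those $L$ with distinct eigenvalues, and map to $\Aff^m$ by the characteristic polynomial. By \ref{ss:Rb}, triples with the same polynomial are uniquely isomorphic. So the fibres are $O(V)\times\cY(\ft)$, of dimension $\dim O(V)+n-m$. The sum in \eqref{e:dim} is at least $1$ off $\cY^\circ(\ft)$ and at least $2$ on $Z(\ft)$. Passing to a general fibre proves the proposition.
\end{proof}

\begin{subsec}\label{ss:ty}\emph{Description in terms of $Y$.}
Let $y$ generate an \'etale algebra $E$ of rank $n$, and let $y_i$ be its conjugates. Take $V=E$ and $e=1$, and let $Y$ be multiplication by $y$. The equation $YL-LY=ee^*-1$ has a unique skew-adjoint solution $L_y$. In the basis of idempotents over $\bar K$, its off-diagonal entries are $1/(y_i-y_j)$. Multiplying the equation by $L_y^j$ and taking traces gives $(e,L_y^je)=\Tr L_y^j$. So, if $L_y$ has distinct eigenvalues, $\ft_y=(E,L_y,1)$ is a triple with member $E$.

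By Lemma \ref{l:basic} and the uniqueness of $L_y$, every triple with member $E$ is isomorphic to some $\ft_y$. General triples have members over $\bar K$. Hence $\ft_y$ is a general triple for all $y$ in a dense Zariski open subset of $E$.
\end{subsec}

\begin{prop}\label{p:approx}
Let $\ft$ be a general oriented triple over $k$. For every sufficiently large finite set $T$ of finite places, and all nonempty open sets $\Omega_v\subset\cY^\circ(\ft)(k_v)$, $v\in T$, there exists $Y\in\cY^\circ(\ft)(k)$ lying in every $\Omega_v$ with the following property. At each finite $v\notin T$, the point $Y$ is integral on a fixed model of $\cY(\ft)\smallsetminus Z(\ft)$, and $k[Y]$ is mild.
\end{prop}

\begin{proof}
The monic polynomials divisible by the square of a quadratic form a closed subset of $\Aff^n_\ZZ$, being the image of a finite morphism. Take $T$ so large that the characteristic polynomial maps the model into the complement of this subset, and that for $v\notin T$ the model has $\mathcal O_v$-points and $2d$ is a unit. Choose $Y$ by (SA). For $v\notin T$, Hensel's lemma shows that inertia fixes all but at most three eigenvalues of $Y$. It acts by even permutations, since $\chi_d$ is unramified.
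\end{proof}

\section{Triples over local fields}

In this section $K$ is a nonarchimedean local field. Fix a class in $\cQ_d(R)$. As its representative $(b,c)$ varies, the spaces $\cY(\ft(R,b))$ form an affine bundle. Therefore \emph{the set of representatives for which $\ft(R,b)$ has a given oriented member is open.}

\begin{lem}\label{l:limit}
\begin{enumerate}
\item[(a)] The algebra $R_b$ is a member of $\ft(R,b)$.
\item[(b)] Let $\ft_1,\ft_2$ be triples whose operators $L_1,L_2$ have no common eigenvalue. If $E_i$ is a member of $\ft_i$, then $E_1\times E_2$ is a member of the orthogonal sum $\ft_1\oplus\ft_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P$ be a semisimple operator and $Y$ any operator. Let $Y'$ be the block diagonal part of $Y$ with respect to the eigenspaces of $P$, and assume that each block has distinct eigenvalues. We claim that $K[Y+tP]\cong K[P,Y']$ for $|t|$ large.

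Let $a$ be an eigenvalue of $P$ of multiplicity $r$. As $|t|\to\infty$, the polynomial $t^{r-n}\det(x+ta-Y-tP)$ tends to a nonzero multiple of the characteristic polynomial of the corresponding block. So the eigenvalues of $Y+tP$ are $ta+y+o(1)$, where $(a,y)$ runs over the $n$ joint eigenvalues of $(P,Y')$. This bijection is $\Gamma_K$-equivariant, because $\Gamma_K$ acts by isometries. The claim follows.

For (a), take $P=L^2$ and any $Y\in\cY(\ft)(K)$. By \eqref{e:matrix}, the blocks of size $2$ have eigenvalues $p\pm 1/(2\sqrt b)$.

For (b), take any $Y\in\cY(\ft_1\oplus\ft_2)(K)$. The defining equation splits into separate equations for the four blocks, so we may replace the diagonal blocks by operators defining $E_1$ and $E_2$. Take for $P$ the projection onto the first summand.
\end{proof}

We call a pair $(R,b)$, with $b\in R^*$, \emph{good} if $\ft(R,u^2b)$ has an unramified member for some $u\in R^*$. By Lemma \ref{l:w}(a,b), a good pair satisfies $w(R_b)=0$.

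\begin{prop}\label{p:good}
Assume that the residue characteristic is at least $5$. If $R_b$ is unramified, then $(R,b)$ is good. It is also good if $(R,b)=(R_1\times R_2,(b_1,b_2))$, where $R_2[\sqrt{b_2}]$ is unramified (possibly zero) and one of the following holds:
\begin{enumerate}
\item[(i)] $R_1$ is a ramified quadratic field extension and $-b_1\in R_1^{*2}$;
\item[(ii)] $R_1=K\times K$, $b_1\in\pi R_1^{*2}$ for a uniformizer $\pi$, and $-1,3\in K^{*2}$.
\end{enumerate}
\end{prop}

\begin{proof}
The first assertion follows from Lemma \ref{l:limit}(a). The substitution $(Y,L)\mapsto(Y/t,tL)$, $t\in K^*$, does not change the members, and allows us to separate eigenvalues. By Lemma \ref{l:limit} it therefore suffices to treat $(R_1,b_1)$ with $n=4$.

Let $\mu,\nu$ be the two conjugates of $-1/(4b_1)$, and let the diagonal of $Y$ be $(p,p,q,q)$. Put $P=x-p$, $Q=x-q$ and $\kappa=16\mu\nu/(\mu-\nu)^2$. The off-diagonal part of \eqref{e:matrix} is a skew matrix. Expanding in its principal minors gives
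$$\det(x-Y)=P^2Q^2+\mu Q^2+\nu P^2+\kappa(\mu+\nu)PQ+\mu\nu(1+\kappa)^2 .$$

In case (i), write $R_1=K(\sqrt\pi)$. Since $1+\sqrt\pi$ is a square in $R_1$, we may take
$$\mu=1+\sqrt\pi,\qquad \nu=1-\sqrt\pi,\qquad p=-q=2/\sqrt\pi .$$
Then $\kappa=4/\pi-4$, and
$$\det(x-Y)=x^4-6x^2+8x+33-9\pi .$$
The reduction of this polynomial has derivative $4(x-1)^2(x+2)$ and takes the values $36$ and $9$ at $1$ and $-2$. So it is separable, and $K[Y]$ is unramified.

In case (ii), let $r_0=-(2-\sqrt3)^2$. This is a root of $r^2+14r+1$ that is simple modulo $\pi$, and $r_0-1=-4(2-\sqrt3)$ is a unit. The unit $r=r_0+\pi$ is a square, so we may take $\mu=\pi$ and $\nu=r\pi$. Then $1+\kappa=(r^2+14r+1)/(r-1)^2$ has valuation $1$. For $p=q=0$ we get
$$\det(x-Y)=\big(x^2+\mu(1+\kappa)\big)\big(x^2+\nu(1+\kappa)\big).$$
The two constant terms are distinct and have valuation $2$. Again $K[Y]$ is unramified.
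\end{proof}

\section{Proofs: the case of a fixed discriminant}\label{s:fixed}

We first construct the triple.

\begin{prop}\label{p:global}
Let $S$ be a finite set containing the archimedean places, with $6$ and $d$ units outside $S$. For $v\in S$ let $R_v$ be an \'etale $k_v$-algebra of rank $m\ge2$, and let $(b_v,c_v)\in\cQ_d(R_v)$. Assume that $\sum_{v\in S}\inv_v w((R_v)_{b_v})=0$. Then there exist an \'etale $k$-algebra $R$ and $(b,c)\in\cQ_d(R)$ such that:
\begin{enumerate}
\item[(a)] for finite $v\in S$, some isomorphism $R\otimes k_v\cong R_v$ takes the class of $(b,c)$ to that of $(b_v,c_v)$;
\item[(b)] for archimedean $v$, we have $R_b\otimes k_v\cong(R_v)_{b_v}$;
\item[(c)] $(R,b)$ is good at every $v\notin S$.
\end{enumerate}
\end{prop}

We may assume that $b_v$ generates $R_v$. We need two lemmas.

\begin{lem}\label{l:R}
There is an \'etale $k$-algebra $R$ with $\cQ_d(R)\ne\emptyset$ and $R\otimes k_v\cong R_v$ for $v\in S$, whose inertia groups outside $S$ are trivial or generated by a transposition.
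\end{lem}

\begin{proof}
To a point $(a_1,\dots,a_{m-1},c)\in\Aff^m$ attach the polynomial
$$g=x^m+a_1x^{m-1}+\dots+a_{m-1}x+(-1)^mdc^2 .$$
If $g$ is separable and $c\neq0$, then $(x,c)\in\cQ_d(k[x]/g)$. The locus $Z'$ where $g$ has fewer than $m-1$ distinct roots has codimension $2$. Give $a_i$ weight $2i$ and $c$ weight $m$. Weighted scaling does not change the algebra $k[x]/g$.

By weak approximation, choose $P_0\in\Aff^m(k)$ close, for every $v\in S$, to the point given by $c_v$ and the characteristic polynomial of $b_v$. Choose $P_1\in\Aff^m(k)$ for which $g$ has $m$ distinct roots in $k$, one in $dk^{*2}$ and the others in $k^{*2}$. Choose a polynomial map $\gamma\colon\Aff^1\to\Aff^m$ with $\gamma(0)=P_0$ and $\gamma(1)=P_1$, such that each coordinate of weight $j$ has degree at most $2j$ and its coefficient of $t^{2j}$ is the corresponding coordinate of $P_0$. Adding $t(t-1)u$ to $\gamma$ preserves these conditions. Since $Z'$ has codimension $2$, for general $u\in k^m$ the resulting curve misses $Z'$. Then it also misses $Z'$ modulo $v$ for all $v$ outside a finite set $S'\supset S$.

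Choose $t\in k$ close to $0$ at the finite places of $S$, close to $1$ at the places of $S'\smallsetminus S$, and integral elsewhere. Adding a large and highly divisible integer, we make $t$ large at all archimedean places. At those places $\gamma(t)$ is close to $P_0$ up to weighted scaling. The algebra attached to $\gamma(t)$ is as required.
\end{proof}

As a permutation module, $M\subset\FF_2^m$ is the subspace of vectors with sum zero, and $M^\vee=\FF_2^m/\langle(1,\dots,1)\rangle$. For a cocycle $\eta$ with values in $M^\vee$, let $\eta_{ij}$ be the sum of its $i$th and $j$th coordinates. On the subgroup fixing $i$ and $j$, this is a homomorphism depending only on the class of $\eta$.

\begin{lem}\label{l:inj}
Let $m\ge3$, and assume that $R$ has Galois group $S_m$ over $k(\mu_{12})$. Let $\Gamma'\subset\Gamma_{k(\mu_{12})}$ be the subgroup fixing $1$ and $2$. Then $\eta\mapsto\eta_{12}$ is an injection $H^1(k,M^\vee)\to\Hom(\Gamma',\FF_2)$.
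\end{lem}

\begin{proof}
Suppose that $\eta_{12}$ vanishes on $\Gamma'$. By conjugation, each $\eta_{ij}$ vanishes on the elements of $\Gamma_{k(\mu_{12})}$ fixing $i$ and $j$. Hence $\eta$ factors through $S_m\times\Gal(k(\mu_{12})/k)$. On the second factor it takes values in $(M^\vee)^{S_m}=0$.

Let $s_i=(i\ \,i+1)$. The coordinates of $\eta(s_i)$ outside $\{i,i+1\}$ are all equal, so we may take them to be $0$. The relation $s_i^2=1$ and the inequality $m\ge3$ force the remaining two coordinates to be equal, say to $a_i$. Choose $x\in\FF_2^m$ with $x_i+x_{i+1}=a_i$ for all $i$. Then $\eta$ is the coboundary of $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:global} for $m\ge3$]
Add to $S$ places split in $k(\mu_{12})$, with unramified algebras $R_v$ of all cycle types and units $b_v$ of norm $d$. These pairs are good, so this enlargement is harmless. Take $R$ from Lemma \ref{l:R}. Its Galois group over $k(\mu_{12})$ meets every conjugacy class of $S_m$, hence equals $S_m$ by Jordan's lemma.

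Fix $(b_0,c_0)\in\cQ_d(R)$. Let $T\supset S$ be a finite set outside which $R$ is unramified and $b_0$ is a unit. For $v\in T\smallsetminus S$ we choose $b_v\in (R\otimes k_v)^*$ of norm $d$ giving a good pair, and put $c_v=1$. If $R$ is unramified at $v$, we take a unit. Otherwise $R\otimes k_v=R_1\times R_2$, with $R_1$ ramified quadratic and $R_2$ unramified and nonzero. We then take $b_v=(-1,b_2)$, with $b_2$ a unit of norm $d$, and apply Proposition \ref{p:good}(i). For $v\in T$, let $\xi_v\in H^1(k_v,M)$ be the class of $(b_v/b_0,c_v/c_0)$.

The classes $\eta\in H^1(k,M^\vee)$ unramified outside $T$ form a finite group. By Lemma \ref{l:inj} there exists $\sigma\in\Gamma'$ such that
$$\eta_{12}(\sigma)=\sum_{v\in T}\langle\xi_v,\eta\rangle\quad\text{for all these }\eta .$$
By Chebotarev's theorem, we may take for $\sigma$ a Frobenius element at a place $\ell\notin T$. Then $-1,3\in k_\ell^{*2}$ and $R\otimes k_\ell=k_\ell\times k_\ell\times R_2$. Let $\pi$ be a uniformizer at $\ell$, and let $\xi_\ell$ be the class of $((\pi,\pi,1),\pi)$. It is the image of $\pi$ under the embedding $\mu_2\to M$ on the first two coordinates, so $\langle\xi_\ell,\eta\rangle=\eta_{12}(\sigma)$.

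Apply (PT), with $\xi_v=0$ at the remaining places, and multiply $(b_0,c_0)$ by the resulting class $\xi$. We obtain $(b,c)$ satisfying (a), (b), and (c) away from $\ell$. By global reciprocity, $w(R_b)$ vanishes at $\ell$ as well. At $\ell$ we have $b=(\beta_1,\beta_2,b_2)$, where $\beta_1,\beta_2$ have odd valuation and $R_2[\sqrt{b_2}]$ is unramified. Lemma \ref{l:w}(c) gives $(\beta_1,\beta_2)=0$. Since $-1$ is a square, $\beta_1\beta_2$ is a square. So the pair is good at $\ell$ by Proposition \ref{p:good}(ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:global} for $m=2$]
Put $D=k[\sqrt d]$. To $\theta=(s+c\sqrt d)/2\in D^*$ with $c\neq0$ attach
$$R=k[x]/(x^2-2sx+dc^2),\qquad (b,c)=(x,c).$$
The square roots of the conjugates of $b$ are $\pm\sqrt\theta\pm\sqrt{\bar\theta}$. So $R_b$ depends only on $\theta$ modulo squares, and is unramified at every $v\notin S$ where $\theta$ is a unit. The local data come from elements $\theta_v\in(D\otimes k_v)^*$.

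We approximate them by (D). If $D$ is a field, this introduces one extra place $\ell$ of $k$, split in $D$. If $D=k\times k$, we choose the first coordinate with an extra place $\ell'$. We then choose the second coordinate close to $-1$ at $\ell'$, with another extra place $\ell$. In both cases (a) and (b) hold.

At an extra place, one of $\theta,\bar\theta$ is a uniformizer and the other is a unit. So $R$ is ramified there, $s=\theta+\bar\theta$ is a unit, and $b$ is $s$ times a square. By Proposition \ref{p:good}(i), the pair is good if $-s$ is a square. This holds at $\ell'$ by construction. It holds at $\ell$ by reciprocity and Lemma \ref{l:w}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fixed}]
Condition \eqref{e:rec} is necessary by Lemma \ref{l:w}(b) and reciprocity.

Conversely, assume \eqref{e:rec}. We may enlarge $S$ by imposing unramified conditions at the new places. So we may assume that $6$ and $d$ are units outside $S$. We also add places split in $k(\sqrt d)$ with Frobenius elements in all conjugacy classes of $A_n$. By Jordan's lemma, the image of any solution then contains $A_n$.

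For $v\in S$, let $E_v$ be the oriented algebra of $\rho_v$. By \ref{ss:ty} and \ref{ss:Rb}, it is a member of an oriented triple given by some $(R_v,b_v,c_v)$. The algebras $E_v$ and $(R_v)_{b_v}$ have the same trace form, hence the same invariant $w$. So Proposition \ref{p:global} applies and gives $R$ and a class in $\cQ_d(R)$.

Using weak approximation for $u\in R^*$ and the openness noted at the start of \S4, choose a representative $(b,c)$ such that $\ft=\ft(R,b)$ is general, has the oriented member $E_v$ at each finite $v\in S$, and has an unramified member at each of the finitely many $v\notin S$ where $R_b$ ramifies. At every other $v\notin S$ it has the unramified member $R_b\otimes k_v$, by Lemma \ref{l:limit}(a).

Proposition \ref{p:approx} now gives a member $E$ over $k$ which is mild outside $S$ and has the required localizations at the finite places of $S$. At a real place, $E$ and $E_v$ have trace forms of the same signature. So the two complex conjugations are conjugate in $S_n$. They are then conjugate under $A_n$, because an element of order at most $2$ commutes with a transposition.
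\end{proof}

\section{Proofs: the case of a double cover}\label{s:cover}

To correct a lift at the places of $S$ one twists it by a quadratic character, and this creates new ramification of order $2$. We confine that ramification to auxiliary places and then remove it by moving the algebra in a family.

\begin{proof}[Proof of Theorem \ref{t:cover}]
Enlarge $S$ as in the proof of Theorem \ref{t:fixed}. Since $\wt A_n$ is nonsplit, the image of any solution then contains $\wt A_n$.

\emph{Step 1: a solution away from auxiliary places.}
Consider the finite quotient of the id\`ele class group by $\prod_{v\in S}k_v^{*2}\times\prod_{v\notin S}\mathcal O_v^*$. Choose a finite set $A$ of places outside $S$ whose uniformizers generate it.

For $v\in A$ take $R_v=R_1\times k_v^{m-2}$, with $R_1$ ramified quadratic, and $b_v=(-1,b_2)$, with $b_2$ a unit of norm $d$. This is possible because $m\ge3$ or $d=1$. By Proposition \ref{p:good}(i) the pair is good. So the algebra
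$$E_v=(R_v)_{b_v}=\big(R_1\otimes k_v[\sqrt{-1}]\big)\times(\text{an unramified algebra})$$
has $w(E_v)=0$. Orient it arbitrarily.

Apply Theorem \ref{t:fixed} to $S\cup A$, with the images of the $\wt\rho_v$ and the algebras $E_v$. We get an oriented algebra $E$ over $k$. The class $w(E)$ vanishes everywhere locally, so $E$ has a lift $\wt\rho\colon\Gamma_k\to\wt S_n$. By the choice of $A$, there is a quadratic character with any prescribed localizations in $S$ and any prescribed finite set of ramified places outside $S\cup A$. After twisting, $\wt\rho$ has the localizations $\wt\rho_v$ and is mild outside $S\cup A$.

\emph{Step 2: a lift in a family.}
Let $\cG$ be the open subset of the affine space $E$ consisting of the generators $y$ for which $\ft_y$ is a general triple. Set
$$\cW=\{(y,Y):\ y\in\cG,\ Y\in\cY(\ft_y)\}\cong\cG\times\Aff^{n-m},$$
with zero section $Y=y$. Let $\cW^\circ$ and $Z$ be the unions of the $\cY^\circ(\ft_y)$ and of the $Z(\ft_y)$. The members define an $S_n$-torsor $P$ over $\cW^\circ$ with constant sign character $\chi_d$. Since $Z$ has codimension at least $2$, the inertia group of $P$ along each divisor of $\cW$ has order $1$ or $3$.

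Call a lift of $P$ to $\wt S_n$ \emph{odd} if its inertia groups along the divisors of $\cW$ have odd order. We claim that there is an odd lift $\wt P$ whose restriction to the zero section is the constant lift $\wt\rho$.

By Lemma \ref{l:w}(b) and purity, $w(P)$ lies in $\Br\cW=\Br\cG$. It vanishes on the zero section, so it is zero. Thus $P$ lifts over $k(\cW)$. Since $\Pic\cW=0$, a twist by a rational function makes the lift odd, and by purity it then extends over $\cW^\circ$. Odd lifts form a torsor under $H^1(\cW,\ZZ/2)=H^1(\cG,\ZZ/2)$. This proves the claim. It also shows that, over any extension of $k$, an odd lift is determined by its restriction to the zero section.

Let $\wt P^\nu$ be the normalization of $\cW\smallsetminus Z$ in $\wt P$. The stabilizer of a geometric point of $\wt P^\nu$ maps to a group of even permutations of at most three letters, so it lies in a cyclic group of order $6$. By purity of the branch locus it is generated by inertia groups of divisors, so it has odd order. Hence \emph{$z$ acts freely on $\wt P^\nu$.}

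\emph{Step 3: the auxiliary places.}
Let $v\in A$. We show that $\wt P$ has an unramified fibre at some point of $\cW^\circ(k_v)$.

Since $(R_v,b_v)$ is good, some general triple $\ft(R_v,u^2b_v)$ has an unramified member. It also has the member $E_v$, by Lemma \ref{l:limit}(a). By \ref{ss:ty} it is therefore of the form $\ft_y$ with $y\in\cG(k_v)$. So $P$ has an unramified fibre at some $x\in\cW^\circ(k_v)$.

Let $h$ be the automorphism of $E\otimes k_v\cong E_v$ which changes the sign of $\sqrt{-1}$ in the first factor. Inertia at $v$ and $h$ act as distinct double transpositions of the same four letters, so their lifts have commutator $z$. Thus conjugation by a lift of $h$ multiplies $\wt\rho|_{\Gamma_{k_v}}$ by a \emph{ramified} quadratic character $\chi$.

The automorphism $h$ acts on $\cW_{k_v}$ by $(y,Y)\mapsto(hy,hYh^{-1})$, compatibly with $P$. The pull-back $h^*\wt P$ is an odd lift of $P$, and on the zero section it is $\wt\rho\chi$. By Step 2, it is the twist of $\wt P$ by $\chi$. Hence the fibre of $\wt P$ at one of the points $x$, $hx$ is unramified.

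\emph{Step 4: approximation.}
By weak approximation, choose $y\in\cG(k)$ such that, for each $v\in A$, the torsor $\wt P$ has an unramified fibre over $\cY^\circ(\ft_y)(k_v)$. Apply Proposition \ref{p:approx} to $\ft_y$. We take $T$ to contain $A$ and the finite places of $S$. We also take it so large that the restriction of $\wt P^\nu$ extends to a finite $\wt S_n$-scheme over the model, on which $z$ acts freely. For $v\in A$ let $\Omega_v$ be the set where the fibre of $\wt P$ is unramified. For the other $v\in T$ let $\Omega_v$ be a small neighbourhood of $y$. Let $\wt\rho\,'$ be the fibre of $\wt P$ at the resulting point $Y$.

By construction, $\wt\rho\,'$ is unramified in $A$ and agrees with $\wt\rho$ at the other places of $T$. At a finite $v\notin T$, its image in $S_n$ is mild. Its inertia group fixes a geometric point of the special fibre of the finite scheme above, so it does not contain $z$. Hence $\wt\rho\,'$ is mild at $v$.

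It remains to consider a real place $v$. All members of $\ft_y$ have the same trace form, so complex conjugation has the same image $\tau\in S_n$ for $\wt\rho$ and $\wt\rho\,'$, up to $A_n$-conjugacy. If $\tau\neq1$, its two lifts are conjugate under $\wt A_n$: use $(12)(34)$ when $\tau=(12)$, and $(13)(24)$ when $\tau=(12)(34)\cdots$. If $\tau=1$, the trace form is positive definite, so every real $Y$ is diagonalizable. By \eqref{e:trace}, the compression of $ee^*$ to an eigenspace is the identity, so the eigenspaces have dimension $1$. Hence $\cY^\circ(\ft_y)(k_v)$ is the whole real affine space. It is connected, so the class of the fibre of $\wt P$ is constant on it. In both cases $\wt\rho\,'$ agrees with $\wt\rho$ at $v$.
\end{proof}

\section{Proofs: the general case}\label{s:general}

We now deduce Theorem \ref{t:main}. Through the $H$-torsor $\SL_N\to X$, the classes $w$ and $(\sgn,a)$, for $a\in k^*$, define elements of $\Br X$.

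\begin{proof}[Proof of Theorem \ref{t:main}]
Let $(x_v)\in X(\mathbf A)_\cC^{\Br}$. Let $S$ be a finite set containing the archimedean places and the divisors of $n!$, with $x_v\in X(k_v)_\cC$ for $v\notin S$. The group $\SL_N$ has weak approximation and preserves the sets $X(k_v)_\cC$. So it suffices to find a homomorphism $\Gamma_k\to H$ with the classes of the $x_v$ in $S$, and with types trivial or in $\cC$ outside $S$. We may add to $S$ any place $v$ together with any point of $X(k_v)_\cC$.

Given one class $\alpha\in(\Br X)[2]$, we can arrange in this way that
\begin{equation}\label{e:alpha}
\sum_{v\in S}\inv_v\alpha(x_v)=0 .
\end{equation}
If $\alpha\in\Br_\cC X$, this holds for large $S$ by hypothesis. Otherwise $\alpha$ is nonzero at a point of $X(k_v)_\cC$ for some $v\notin S$, and we add this point if necessary.

For $H=A_n$, take $\alpha=w$ and apply Theorem \ref{t:fixed}. For $H=\wt A_n$, apply Theorem \ref{t:cover}.

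Let $H=S_n$ or $\wt S_n$. Since $\cC$ generates $H$, some type in $\cC$ lies over the conjugacy class of an odd permutation $g$. Let $\wt g$ be a lift of $g$ to $\wt S_n$.

Consider a place $\ell\nmid n!$ with residue field of order $q$, and an element $d$ of odd valuation at $\ell$. There is a tame homomorphism $\rho_\ell\colon\Gamma_{k_\ell}\to S_n$ sending a generator of inertia to $g$ and Frobenius to an element $f$ with $fgf^{-1}=g^q$. Replacing $f$ by $fg$ if necessary, we make its sign character equal to $\chi_d$. The invariant $w(\rho_\ell)$ vanishes if and only if $\wt f\,\wt g\,\wt f^{-1}=\wt g^{\,q}$, where $\wt f$ is a lift of $f$. There are two cases.

(1) \emph{$\wt g$ is conjugate to $z\wt g$.} The conjugating element can be taken even, after multiplication by $\wt g$. Multiplying $f$ by its image changes $w(\rho_\ell)$ and keeps the sign character. So $w(\rho_\ell)$ can be chosen freely.

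(2) \emph{$\wt g$ is not conjugate to $z\wt g$.} For $j\in\widehat\ZZ^*$, the element $\wt g^{\,j}$ is conjugate to $z^{\varepsilon(j)}\wt g$ for a unique $\varepsilon(j)\in\ZZ/2$, and $\varepsilon$ is a homomorphism. Its composite with the cyclotomic character is some $\chi_a$, unramified at finite places not dividing $n!$. The invariant $w(\rho_\ell)$ is given by $\varepsilon(q)$, so it equals $(d,a)$. In this case we first arrange \eqref{e:alpha} for $\alpha=w+(\sgn,a)$.

By (D), choose $d\in k^*$ such that $\chi_d$ is the sign character of $x_v$ for $v\in S$, and is ramified at exactly one place $\ell$ outside $S$. We can then choose $\rho_\ell$ as above with
$$\sum_{v\in S}\inv_v w(x_v)+\inv_\ell w(\rho_\ell)=0 .$$
In case (1) this is clear. In case (2) the left side equals $\sum_v\inv_v(d,a)$, taken over all places, which is zero.

If $H=S_n$, Theorem \ref{t:fixed} for $S\cup\{\ell\}$ finishes the proof. If $H=\wt S_n$, all $w(x_v)$ vanish, so $\rho_\ell$ lifts to $\wt S_n$. After twisting by a ramified quadratic character if necessary, the lift has type in $\cC$. We conclude by Theorem \ref{t:cover} for $S\cup\{\ell\}$.
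\end{proof}

\end{document}
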